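# Twisted Yangians and the monodromy of the trigonometric boundary Casimir connection

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $(\mathfrak g,\theta)$ be an irreducible symmetric pair and $Y^\imath$ its twisted Yangian. We construct a flat trigonometric connection on the Cartan subspace of $(\mathfrak g,\theta)$, with coefficients in $Y^\imath$. If the pair has rank at least two, we prove that its monodromy is given by the $\imath$quantum Weyl group of the affine $\imath$quantum group $\mathbf U^\imath$. This answers a question of Bodish and Motorin in that range. The two sides are compared through a dense embedding of $\mathbf U^\imath$ into the completion of $Y^\imath$, which is an isomorphism of completions if $\mathfrak g^\theta$ is semisimple. The proof uses relative fiber functors to obtain isomorphisms compatible with Levi subalgebras, and glues these over the affine diagram.

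## 1. Introduction

### 1.1.

The monodromy of the rational Casimir connection of a Lie algebra $\mathfrak g$ is described by the quantum Weyl group of $U_\hbar\mathfrak g$ [TL3, ATL2]. Toledano Laredo introduced a trigonometric version with coefficients in the Yangian, and conjectured that the quantum loop algebra describes its monodromy [TL2]. The case of $\mathfrak{sl}_2$ is proved in [GTL2].

For split symmetric pairs, Bodish and Kalmykov defined a rational *boundary* Casimir connection [BK]. Bodish and Motorin identified its monodromy for $\mathfrak{so}_m\subset\mathfrak{sl}_m$ with the $\imath$quantum Weyl group of Wang and Zhang [BM, WZ1, WZ2]. They asked whether there is a trigonometric boundary connection, with coefficients in the twisted Yangian, whose monodromy is given by the $\imath$quantum Weyl group of affine type [BM, §1.2].

### 1.2.

We answer this question without assuming that the pair is split. The connection is
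$$\nabla=d-\frac{\hbar}{\pi\mathrm i}\sum_{\beta>0}\pi\cot(\pi\beta)\,t_\beta\,d\beta-\widetilde J(d\mu).$$
Here $\beta$ runs over restricted roots, the $t_\beta$ are partial Casimir elements of $\mathfrak g^\theta$, and $\widetilde J$ denotes the degree one generators of $Y^\imath$. We prove that $\nabla$ is flat (Theorem 3.2). In rank at least two, we construct an embedding
$$\Psi:\mathbf U^\imath\longrightarrow\widehat{Y}{}^\imath$$
which has dense image and takes the $\imath$quantum Weyl group operators to the monodromy of $\nabla$ (Theorem 6.3).

The map $\Psi$ is a twisted analogue of the homomorphism of Gautam and Toledano Laredo [GTL1]. The closest earlier results known to us obtain twisted Yangians as degenerations of affine $\imath$quantum groups, in type A [CG] and for split pairs [LWZ].

### 1.3.

Our starting point is an idea of Appel and Toledano Laredo [ATL1]. A fiber functor identifies a quantum group with a completed enveloping algebra. This identification respects a Levi subalgebra provided the functor factors through a *relative* fiber functor, with values in modules over that subalgebra.

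We apply this to the finite type subdiagrams of an affine Satake diagram, which label the faces of an alcove. For each face we obtain an isomorphism between an $\imath$quantum group of finite type and an enveloping algebra. Relative fiber functors make these isomorphisms agree along common walls. Since $\mathbf U^\imath$ is the amalgam of its subalgebras of rank at most two, parallel transport for $\nabla$ glues them into $\Psi$.

### 1.4.

Because they must be compared with a connection, our relative twists are not built from Verma modules as in [ATL1]. We adapt instead the differential twist of [TL3]. A boundary version of it was studied by Xu in type AI [Xu], using the cyclotomic KZ equations [En]. These equations were related to Letzter's coideals in [DNTY]. Using monodromy to map a multiplicative algebra to its degeneration goes back to Cherednik's work on affine Hecke algebras [Ch].

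The parameter $\hbar$ is formal throughout. We do not prove the monodromy theorem for pairs of rank one.

### 1.5. Outline of the paper

Section 2 fixes notation and recalls affine $\imath$quantum groups. In Section 3 we define $\nabla$ and prove that it is flat. Relative twists are constructed in Section 4, and used in Section 5 to obtain the local isomorphisms. These are glued in Section 6.

## 2. Symmetric pairs and affine $\imath$quantum groups

### 2.1. Symmetric pairs

Let $\theta\ne\mathrm{id}$ be an involution of a complex semisimple Lie algebra $\mathfrak g=\mathfrak k\oplus\mathfrak p$, with $\mathfrak k=\mathfrak g^\theta$. We assume that $\mathfrak g$ is simple, or the sum of two simple ideals exchanged by $\theta$. Let $G$ be the simply connected group of $\mathfrak g$, and $K=G^\theta$.

Fix an invariant form which is preserved by $\theta$ and positive on the roots. If it is nondegenerate on a subspace $\mathfrak s$ with dual bases $x_a,x^a$, put $C_{\mathfrak s}=\sum x_ax^a$ and $\Omega_{\mathfrak s}=\sum x_a\otimes x^a$.

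Choose a Cartan subalgebra $\mathfrak h=\mathfrak h^\theta\oplus\mathfrak a$ with $\mathfrak a$ maximal abelian in $\mathfrak p$, and a compatible positive system. Let $(X,\tau)$ be the Satake diagram, so that $\theta=-w_X\tau$ on $\mathfrak h$. The *rank* of the pair is $\dim\mathfrak a$. The centralizer of $\mathfrak a$ is $\mathfrak l=\mathfrak m\oplus\mathfrak a$, with $\mathfrak m\subset\mathfrak k$. We write $\bar\gamma$ for the restriction of a root $\gamma$ to $\mathfrak a$.

For a restricted root $\beta$, set $\mathfrak k_\beta=(\mathfrak g_\beta+\mathfrak g_{-\beta})^\theta$ and $t_\beta=C_{\mathfrak k_\beta}$. The element $t_\beta$ has components $t^\pm_\beta$ of $\mathfrak a$-weight $\pm2\beta$, and
$$t^0_\beta=\tfrac12\sum_{\bar\gamma=\beta}(x_\gamma x_{-\gamma}+x_{-\gamma}x_\gamma),\qquad (x_\gamma,x_{-\gamma})=1,$$
of weight zero.

### 2.2. The affine diagram

Extend $\theta$ to $L\mathfrak g=\mathfrak g[t^{\pm1}]$ by $t\mapsto t^{-1}$, and set $\widehat{\mathfrak k}=(L\mathfrak g)^\theta$. The affine Dynkin diagram, together with $X$ and the extension of $\tau$, is a Satake diagram. Nodes outside $X$ are called *white*.

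Let $\bar T_w$ be the Tits lifts and $\omega$ the Chevalley involution. The Chevalley generators can be chosen so that $\theta=\operatorname{Ad}(s\bar T_{w_X})\tau\omega$ with $s$ in the torus [Ko, §2]. For white $j$, this gives
$$\theta(f_j)=\varepsilon_j\bar T_{w_X}(e_{\tau j}).$$
We take $\varepsilon_j=-1$ if $\alpha_j(2\rho_X^\vee)$ is even, and $\varepsilon_j=-\varepsilon_{\tau j}=\pm\mathrm i$ if it is odd. The odd case occurs only when $j,\tau j$ are the two ends of a type A component of $X\cup\{j,\tau j\}$.

Let $\mathbb D$ be the set of $\tau$-orbits of white nodes. Regard the root $\gamma+n\delta$ as the function $\bar\gamma+n$ on $\mathfrak a$. Each $i\in\mathbb D$ then gives an affine function $\bar\alpha_i$. The inequalities $\bar\alpha_i>0$ define a simplex in $\mathfrak a_{\mathbb R}$, the *alcove*.

For $D\subsetneq\mathbb D$, let $\mathfrak g_D\subset L\mathfrak g$ be generated by $\mathfrak h$ and the $e_j,f_j$ with $j$ in $X$ or in an orbit belonging to $D$. Evaluation at $t=1$ identifies $\mathfrak g_D$ with the centralizer of $\exp(2\pi\mathrm i p)$ in $\mathfrak g$, where $p$ lies in the open face defined by $\bar\alpha_i=0$, $i\in D$. In particular $\mathfrak g_\emptyset=\mathfrak l$. Put
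$$\mathfrak k_D=\mathfrak g_D^\theta,\qquad t_D=C_{\mathfrak k_D}-C_{\mathfrak m}.$$
We abbreviate $\{i\}$ to $i$. Let $\varpi_i\in\mathfrak a\cap[\mathfrak g_i,\mathfrak g_i]$ be the vector on which the linear part of $\bar\alpha_i$ equals $1$.

Let $w_i$ be the longest element of the Weyl group of $\mathfrak g_i$, and $j\mapsto j^*$ the corresponding diagram involution. It preserves $X$, and $\varepsilon_j\varepsilon_{j^*}=1$ for $j\in i$. The element $r_i=w_iw_X=w_Xw_i$ permutes the simple roots of $X$, and acts on $\mathfrak a$ as the reflection in the $i$th wall. The lifts $n_i=\bar T_{r_i}$ satisfy the same braid relations as the $r_i$ [WZ1, §2].

Each $n_i$ commutes with $\omega$, $\tau$, $\bar T_{w_X}$ and $s$. For $s$ in the odd case, this is because $r_i$ fixes $\operatorname{diag}(1,0,\dots,0,1)$. Fixed points of involutions of simply connected groups are connected, so $n_i$ evaluates at $t=1$ to an element of the subgroup of $K$ generated by $\exp\mathfrak k_i$.

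### 2.3. Affine $\imath$quantum groups

Set $q=e^\hbar$ and $h=\hbar/\pi\mathrm i$. Let $\mathbf U$ be the $\hbar$-adic Drinfeld–Jimbo deformation of $U(L\mathfrak g)$. It is generated by $\mathfrak h,E_j,F_j$, with $K_j=q^{\alpha_j}$ and
$$\Delta E_j=E_j\otimes1+K_j\otimes E_j,\qquad\Delta F_j=F_j\otimes K_j^{-1}+1\otimes F_j .$$
Let $\mathbf U_D\subset\mathbf U$ be the subalgebra quantizing $U\mathfrak g_D$. We write $T_w$ for Lusztig's operators $T''_{w,1}$, and $T_X=T_{w_X}$. We use the standard formulae [Lus]
$$T_{w_i}(E_j)=-F_{j^*}K_{j^*},\qquad T_{w_i}(F_j)=-K_{j^*}^{-1}E_{j^*},\tag{2.1}$$
$$T_{w_i}^2=\bar T_{w_i}^2\,q^{C_{\mathfrak g_i}-C_{\mathfrak h}},\qquad T_X^2=\bar T_{w_X}^2\,q^{C_{\mathfrak l}-C_{\mathfrak h}}.\tag{2.2}$$
In (2.2), Casimir elements act on finite-dimensional simple modules by their classical eigenvalues.

The *affine $\imath$quantum group* $\mathbf U^\imath$ [Le, Ko] is the closed subalgebra generated by $\mathfrak h^\theta$, the $E_x,F_x$ with $x\in X$, and the elements
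$$B_j=F_j+\varsigma_j\,T_X(E_{\tau j})K_j^{-1},\qquad\varsigma_j=\varepsilon_j\,q^{-(\bar\alpha_j,\bar\alpha_j)},$$
for white $j$. Let $\mathbf U^\imath_D$ be generated by those of these elements which lie in $\mathbf U_D$. For $j\in i$, and any value of the parameter $\varsigma_j$, we have [Ko, §5]
$$\Delta B_j-B_j\otimes K_j^{-1}\in\mathbf U^\imath_\emptyset\otimes\mathbf U_i.\tag{2.3}$$

### 2.4. The $\imath$quantum Weyl group

The rank one quasi $K$-matrix $\Upsilon_i$ is a series in the positive part of $\mathbf U_i[\hbar^{-1}]$ with constant term $1$. It commutes with $\mathbf U^\imath_\emptyset$ and satisfies [WZ1, §3]
$$B_j\Upsilon_i=\Upsilon_iB_j^\sigma,\qquad B^\sigma_j=F_j+\varsigma_{\tau j}K_jT_X^{-1}(E_{\tau j})\qquad(j\in i).\tag{2.4}$$
On finite-dimensional $\mathbf U_i$-modules, the *$\imath$quantum Weyl group operator* is
$$\mathbf T_i=T_{r_i}\Upsilon_i^{-1}.$$
This is the operator $\mathbf T''_{i,+1}$ of [WZ1]. Our $\varsigma_j$ is the distinguished parameter used there, except for the factors $\pm\mathrm i$ in the odd case, which ensure that $B_j$ specializes into $\widehat{\mathfrak k}$.

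By Theorem 5.1 below, $\mathbf T_i$ preserves $\mathbf U_i^\imath$-summands and commutes with $\mathbf U^\imath_i$-linear maps. It therefore acts on every $\mathbf U_i^\imath$-summand of a finite-dimensional $\mathbf U_i$-module. For $X=\emptyset$, explicit formulae for this action are given in [WZ2].

## 3. The trigonometric boundary Casimir connection

### 3.1. Twisted Yangians

Let $Y$ be the Yangian of $\mathfrak g$ over $\mathbb C[\hbar]$, with deformation parameter $2\hbar$. It is generated by $\mathfrak g$ and elements $J(x)$, linear in $x\in\mathfrak g$, such that $[x,J(y)]=J([x,y])$. It is graded by $\deg\hbar=\deg J(x)=1$. It is torsion free, and $Y/\hbar Y=U(\mathfrak g[u])$, with $J(x)\mapsto xu$.

By Drinfeld's new realization [D1] (see also [TL2]), applied to two opposite Borel subalgebras, each of the two families
$$H^\pm(\nu)=J(\nu)\pm\hbar\sum_{\beta>0}\beta(\nu)\,t_\beta^0\qquad(\nu\in\mathfrak a)$$
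is commutative.

The *twisted Yangian* $Y^\imath\subset Y$ is the $\mathbb C[\hbar]$-subalgebra generated by $\mathfrak k$ and
$$\widetilde J(x)=J(x)+\tfrac\hbar2[C_{\mathfrak k},x],\qquad x\in\mathfrak p,$$
see [BR]. For Hermitian pairs there is a one-parameter family of twisted Yangians [Lu], and we consider only this member. The map $\widetilde J$ is $K$-equivariant. We denote completions with respect to the grading by $\widehat Y{}^\imath\subset\widehat Y$.

### 3.2. Flatness

Define $\nabla=d-\mathsf A$ on the complement in $\mathfrak a$ of the hyperplanes $\beta\in\mathbb Z$ by
$$\mathsf A=h\sum_{\beta>0}\pi\cot(\pi\beta)\,t_\beta\,d\beta+\widetilde J(d\mu).$$

**Theorem.** *The connection $\nabla$ is flat. It is invariant under the action of $r_i$ on $\mathfrak a$ combined with $\operatorname{Ad}(n_i)$.*

*Proof.* Invariance follows from the periodicity of the cotangent and the equivariance of $\widetilde J$.

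Let $H$ be a singular hyperplane and $p\in H$ a generic point. Let $\mathfrak g_H$ be the centralizer of $\exp(2\pi\mathrm ip)$, and $\mathfrak k_H=\mathfrak g_H^\theta$. The residue of $\mathsf A$ along $H$ is $h(C_{\mathfrak k_H}-C_{\mathfrak m})\in U\mathfrak k_H[\hbar]$. We claim that

$(*)$ *the part of $\mathsf A$ tangent to $H$ commutes with $\mathfrak k_H$ at $p$.*

If $\nu$ is tangent to $H$, then $\mathfrak k_H$ centralizes $\nu$, hence commutes with $\widetilde J(\nu)$. Roots which are constant on $H$ do not contribute. Group the other roots, of either sign, according to the restriction of $e^{2\pi\mathrm i\beta}$ to $H$. For each class, $\bigoplus\mathfrak g_\beta$ is a $\mathfrak g_H$-module. Hence $\bigoplus\mathfrak k_\beta$ is a $\mathfrak k_H$-module, and $\sum t_\beta$ commutes with $\mathfrak k_H$. This proves $(*)$.

Since $d\mathsf A=0$, the curvature is $\mathsf A\wedge\mathsf A$. By $(*)$, it has no pole along any $H$. Fix a regular dominant $\lambda$ with $\beta(\lambda)\in\mathbb Z$ for all $\beta$. On a generic line $\mu+z\lambda$, the coefficient $[\mathsf A(\nu),\mathsf A(\nu')]$ is a rational function of $e^{2\pi\mathrm iz}$ with no poles in $\mathbb C^\times$. As $\operatorname{Im}z\to\pm\infty$,
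$$\mathsf A(\nu)\longrightarrow\widetilde J(\nu)\mp\hbar\sum\beta(\nu)t_\beta=H^\mp(\nu)\mp2\hbar\sum\beta(\nu)t_\beta^\pm .$$
The coefficient is therefore constant. Computed at $+\mathrm i\infty$, it has only positive $\mathfrak a$-weights, since the $H^-(\nu)$ commute. Computed at $-\mathrm i\infty$, it has only negative ones. Hence it vanishes. ∎

### 3.3. Monodromy

The coefficients of $\mathsf A$ have degree one, so parallel transport takes values in $\widehat Y{}^\imath$. Fix $\mu_0$ in the alcove. For $p$ in the open $i$th wall, transport inside the alcove gives
$$P_i=\lim_{\epsilon\to0}\operatorname{Hol}(p+\epsilon\varpi_i\to\mu_0)\,\epsilon^{ht_i}.$$
By $(*)$, changing $p$ multiplies $P_i$ on the right by an element commuting with $\mathfrak k_i$. The restriction of $\operatorname{Ad}(P_i)$ to $U\mathfrak k_i[[\hbar]]$ is therefore independent of $p$.

A finite-dimensional module $W$ over $Y^\imath/(\hbar-1)$ is *integrable* if the action of $\mathfrak k$ integrates to $K$. Restrictions of finite-dimensional Yangian modules are examples. Multiplying the action of elements of degree $n$ by $\hbar^n$ makes $W[[\hbar]]$ a $\widehat Y{}^\imath$-module.

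The affine braid group of the alcove acts on $W[[\hbar]]$ by monodromy. Its $i$th generator acts as $n_i$ composed with transport from $\mu_0$ to $r_i\mu_0$, along a path making a positive half-turn around the $i$th wall. Moving the half-turn close to the wall shows that this operator is
$$S_i=P_i\,n_i\,q^{t_i}\,P_i^{-1}.\tag{3.1}$$

## 4. Relative twists

### 4.1. Comparison of holonomies

In this section, forms take values in a finite-dimensional subspace of a tensor power of $U\mathfrak g$, and $\operatorname{Hol}(\omega)$ is the transport of $d-h\omega$. Estimates refer to each coefficient of $\hbar$ separately. We write $f\approx g$ if each coefficient of $f-g$ is $O(\epsilon^c)$ for some $c>0$. This relation is preserved by factors which grow like powers of $\log\epsilon$.

Suppose that $dP=h\omega P$, $dP'=h\omega'P'$ and $dv=\omega-\omega'$ along a path. Then
$$d\big(P'^{-1}(1-hv)P\big)=h^2P'^{-1}(\omega'v-v\omega)P.\tag{4.1}$$
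Hence $\operatorname{Hol}(\omega)\approx\operatorname{Hol}(\omega')$ whenever $\int(|\omega|+|\omega'|)=O(|\log\epsilon|)$ and $v=O(\epsilon^c)$.

In particular, a term $e^{-\mathrm i\lambda x}dx/x$ with $\lambda$ real may be replaced by $dx/x$ where $|\lambda x|\le\epsilon^c$. It may be dropped where $|\lambda x|\ge\epsilon^{-c}$, since it has a primitive of size $O(1/|\lambda x|)$.

### 4.2. Connection constants

Let $\mathfrak a$ act by the adjoint action on some of the tensor factors. For an element $y$ and $\nu\in\mathfrak a_{\mathbb R}$, put $y(x)=\operatorname{Ad}(e^{-\mathrm ix\nu})y$. Let $y^\nu$ be the component of $y$ killed by $\nu$. By (4.1), the limit
$$\mathsf M_\nu(y)=\lim_{a\to0,\ b\to\infty}b^{-hy^\nu}\operatorname{Hol}_a^b\big(y(x)\,dx/x\big)\,a^{hy}\tag{4.2}$$
exists. Up to logarithms, the error is $O(a)+O(1/\lambda b)$, where $\lambda$ is the smallest absolute value of a nonzero frequency.

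An element which commutes with every $y(x)$ commutes with $\mathsf M_\nu(y)$. If it is also killed by $\nu$, adding it to $y$ does not change $\mathsf M_\nu(y)$.

### 4.3. Factorization along a wall

Let $\omega=\sum_Hy_H\,d\log\alpha_H$ be a flat form on the complement of finitely many real linear hyperplanes $H=\ker\alpha_H$ in $\mathfrak a$. Assume that the weights of $y_H$ are real multiples of $\alpha_H$, and put $y=\sum y_H$.

Flatness means that $y_H$ commutes with $\sum_{H'\supset L}y_{H'}$ for every codimension two intersection $L\subset H$. Taking weight zero components shows that $\omega^0=\sum y_H^0\,d\log\alpha_H$ is flat as well.

Fix $\nu$ in a chamber, a generic point $\bar\nu$ of one of its walls $H$, and an inward normal $\varpi$. Put $\nu_\epsilon=\bar\nu+\epsilon\varpi$, and let
$$P=\lim_{\epsilon\to0}\operatorname{Hol}_{\nu_\epsilon}^{\nu}(\omega)\,\epsilon^{hy_H},\qquad P^0=\lim_{\epsilon\to0}\operatorname{Hol}_{\nu_\epsilon}^{\nu}(\omega^0)\,\epsilon^{hy^0_H}.$$

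**Proposition.** $\mathsf M_\nu(y)\,P=P^0\,\mathsf M_\varpi(y_H)\,\mathsf M_{\bar\nu}(y)$.

*Proof.* The form $\sum\operatorname{Ad}(e^{-\mathrm i\nu})(y_H)\,d\log\alpha_H$ is flat, because each coefficient is a function of $\alpha_H$ alone. Let $\gamma$ be a segment from $\nu'$ to $\nu$ in the chamber. Consider the rectangle formed by $\epsilon\gamma$, $\epsilon^{-1}\gamma$ and two rays.

By 4.1, transport along $\epsilon\gamma$ is $\approx\operatorname{Hol}_\gamma(\omega)$, and transport along $\epsilon^{-1}\gamma$ is $\approx\operatorname{Hol}_\gamma(\omega^0)$. The rays are described by (4.2). Since $y$ commutes with every $y_H$, and $y^0$ with every $y_H^0$, the powers of $\epsilon$ cancel. Thus
$$\mathsf M_\nu(y)\operatorname{Hol}_\gamma(\omega)=\operatorname{Hol}_\gamma(\omega^0)\,\mathsf M_{\nu'}(y).\tag{4.3}$$

We now compute $\mathsf M_{\nu_\epsilon}(y)$, taking $a=\epsilon$ and $b=\epsilon^{-2}$ and cutting at $R=\epsilon^{-1/2}$. On $[a,R]$, we may replace $\nu_\epsilon$ by $\bar\nu$. On $[R,b]$, we may replace $y-y_H$ by its weight zero part $y'$. The element $y'$ commutes with $y_H$, as one sees from the component of $[y,y_H]=0$ killed by $\bar\nu$. Hence
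$$\operatorname{Hol}_a^b\approx(b/R)^{hy'}(\epsilon b)^{hy_H^0}\,\mathsf M_\varpi(y_H)\,(\epsilon R)^{-hy_H}R^{h(y_H+y')}\,\mathsf M_{\bar\nu}(y)\,a^{-hy}.$$
It follows that
$$\mathsf M_{\nu_\epsilon}(y)\approx\epsilon^{hy_H^0}\,\mathsf M_\varpi(y_H)\,\epsilon^{-hy_H}\,\mathsf M_{\bar\nu}(y).$$
The last factor commutes with $y_H$. Substituting in (4.3) gives the result. ∎

### 4.4. The twist equations

Fix $D\subsetneq\mathbb D$ and a point $\nu$ of the dominant chamber of $\mathfrak g_D$ in $\mathfrak a_{\mathbb R}$. If $D=i$, take $\nu=\varpi_i$. Set
$$\mathcal F_D^{\rm rel}=\mathsf M_\nu(\Omega_{\mathfrak g_D}),\qquad\Theta_D=\mathsf c^{-1}\,\mathsf M_\nu(t_D),\qquad\mathsf c=2^{h(C_{\mathfrak m}-C_{\mathfrak a})/2},$$
where $\mathfrak a$ acts on the second factor of $\Omega_{\mathfrak g_D}$. Then $\mathcal F^{\rm rel}_D$ commutes with $\Delta(\mathfrak l)$, and $\Theta_D$ commutes with $\mathfrak m$. Let $\Phi_D$ be the KZ associator of $\mathfrak g_D$ with parameter $h$.

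**Proposition.** *Write $\mathcal F=\mathcal F_D^{\rm rel}$ and $\Theta=\Theta_D$.*

1. *$\Phi_\emptyset\,\mathcal F_{12}\mathcal F_{12,3}=\mathcal F_{23}\mathcal F_{1,23}\,\Phi_D$. Thus $\mathcal F$ is a tensor structure on the restriction from $\mathfrak g_D$ to $\mathfrak l$.*
2. *$\mathcal F\Delta(\Theta)=(\Theta\otimes1)\,\mathcal G\,\mathcal G'$, where $\mathcal G\in(U\mathfrak k_D\otimes U\mathfrak g_D)[[\hbar]]$ and $\mathcal G'$ commutes with $\Delta(\mathfrak k_D)$.*

*Proof.* Put $\Omega=\Omega_{\mathfrak g_D}$, $\Omega^\theta=(1\otimes\theta)\Omega$ and $C=C_{\mathfrak k_D}$. On the quadrant $x,y>0$, consider the forms
$$\Omega_{12}\,d\log x+\Omega_{23}\,d\log y+\Omega_{13}\,d\log(x+y),$$
$$C_1\,d\log x+\Omega\,d\log y+C_2\,d\log(x+y)+\Omega^\theta\,d\log(2x+y).$$
In each case the sum of the residues commutes with every residue. In the second case, this sum is $\Delta C$. Both forms are therefore flat.

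Conjugate them by $\exp(-\mathrm i(x\nu'+(x+y)\nu''))$, where $\nu',\nu''$ denote $\nu$ in the last two tensor factors. Each coefficient becomes a function of its own linear form, so the forms remain flat.

Let $A$ and $B$ be the residues at $x=0$ and $y=0$, and $E$ the sum of the other residues. A superscript $0$ denotes the nonoscillating part. To the points $(\epsilon^2,\epsilon)$, $(\epsilon^2,\epsilon^{-2})$ and $(\epsilon^{-1},\epsilon^{-2})$ attach the respective frames
$$x^{hA}y^{h(B+E)},\qquad x^{hA}y^{h(B+E)^0},\qquad x^{hA^0}y^{h(B+E)^0}.$$
Note that $A$ commutes with the components of $B+E$ in the grading defined by $y$. Likewise, $(B+E)^0$ commutes with the components of $A$. By 4.1 and (4.2), transport between consecutive points, written in these frames, tends to $\mathsf M(B+E)$ and then to $\mathsf M(A)$.

Exchanging $x,A$ with $y,B$ gives three more points, with transports $\mathsf M(A+E)$ and $\mathsf M(B)$. Between the two first points, the phases may be replaced by $1$. Transport there tends to the associator $\Phi$ of the unconjugated form. Between the two last points, the oscillating terms may be dropped, which gives the associator $\Phi^0$ of the nonoscillating part. The six paths bound a disc, so
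$$\Phi^0\,\mathsf M(A)\,\mathsf M(B+E)=\mathsf M(B)\,\mathsf M(A+E)\,\Phi.$$
For the first form, this is (1).

For the second form, $B+E=2\Omega_{\mathfrak k_D}+C_2$ lies in $U\mathfrak k_D\otimes U\mathfrak g_D$, and $A+E=\Delta C-\Omega$. Since $\mathsf M_\nu(C)=\mathsf c\Theta$, we get
$$\mathsf M(A)=\mathsf c\Theta\otimes1,\qquad\mathsf M(B)=\mathcal F,\qquad\mathsf M(A+E)=\Delta(\mathsf c\Theta).$$
The nonoscillating residues commute with each other, and the one at $2x+y=0$ is $\Omega_{\mathfrak m}-\Omega_{\mathfrak a}$. Hence
$$\Phi^0=2^{h(\Omega_{\mathfrak m}-\Omega_{\mathfrak a})}=\Delta(\mathsf c)(\mathsf c\otimes\mathsf c)^{-1}.$$
Cancelling $\Delta(\mathsf c)$ gives (2), with $\mathcal G=(1\otimes\mathsf c^{-1})\mathsf M(B+E)$ and $\mathcal G'=\Phi^{-1}$. ∎

### 4.5. Triangularity

**Lemma.** *Let $t=t_i$ and $\varpi=\varpi_i$. Then $\mathsf M_{-\varpi}(t)\,q^t\,\mathsf M_\varpi(t)^{-1}=q^{t^0}R$, where $R-1$ has only positive $\varpi$-weights.*

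*Proof.* Let $P(x)\sim x^{ht}$ be the solution of $dP=h\,t(x)P\,dx/x$ normalized at $0$, continued to the upper half-plane. The function $x^{-ht^0}P$ tends to $\mathsf M_\varpi(t)$ at $+\infty$, and to $q^{-t^0}\mathsf M_{-\varpi}(t)q^t$ at $-\infty$. Thus $R$ is the regularized transport from $+\infty$ to $-\infty$.

It may be computed on any line $x=s+\mathrm iM$ with $M>0$, because the vertical segments at infinity do not contribute. On this line, $t(x)=\operatorname{Ad}(e^{M\varpi})t(s)$. Hence $\operatorname{Ad}(e^{-M\varpi})R$ is the regularized transport of $t(s)\,ds/(s+\mathrm iM)$.

Apply (4.1) on each half-line, with $\omega'=t^0ds/(s+\mathrm iM)$ and $v=O(1/|s+\mathrm iM|)$. This shows that $\operatorname{Ad}(e^{-M\varpi})R\to1$ as $M\to\infty$, which is the claim. ∎

### 4.6. Standard twists

Call a counital element $\mathcal F\in1+\hbar\,U\mathfrak g_D^{\otimes2}[[\hbar]]$ of weight zero a *standard twist* if

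- $\mathcal F_{23}\mathcal F_{1,23}\Phi_D=\mathcal F_{12}\mathcal F_{12,3}$,
- $\mathcal F-\mathcal F_{21}\equiv\hbar\sum_{\gamma>0}(x_\gamma\otimes x_{-\gamma}-x_{-\gamma}\otimes x_\gamma)\bmod\hbar^2$,
- $\mathcal F=\mathcal F_{21}$ on tensor products of highest weight vectors.

**Lemma.** *For every standard twist, there is a Hopf algebra isomorphism*
$$\psi:\mathbf U_D\to(U\mathfrak g_D[[\hbar]],\ \mathcal F\Delta\mathcal F^{-1})$$
*which is the identity on $\mathfrak h$ and modulo $\hbar$. It is unique up to $\operatorname{Ad}(e^y)$, with $y\in\hbar\mathfrak h[[\hbar]]$.*

*Proof.* Drinfeld's theorem [D2, D3] provides one twist with such a $\psi$, for which $\mathcal F_{21}q^\Omega\mathcal F^{-1}$ is the universal $R$-matrix. The explicit form of the $R$-matrix shows that this twist is standard.

Two weight zero twists satisfying the first two conditions differ by a gauge transformation of weight zero and a factor $e^\lambda$, with $\lambda\in\hbar\Lambda^2\mathfrak h[[\hbar]]$ [DS, TL1]. The third condition is gauge invariant, and forces $\lambda=0$. This proves existence.

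For uniqueness, note that

$(**)$ *an element $x$ of weight $\alpha_j$ with $\Delta x=x\otimes1+K_j\otimes x$ lies in $\mathbb C[[\hbar]]E_j$.*

Indeed, its leading term is primitive, hence a multiple of $e_j$, and one concludes by induction on the order in $\hbar$. The same holds for $F_j$. ∎

Call $\psi$ *normalized* if $\psi(F_j)$ and $f_j$ agree on the highest vector of the $j$th fundamental module, for every $j$. There is exactly one normalized $\psi$. It therefore commutes with every diagram automorphism which fixes $\mathcal F$.

Standard twists for $[\mathfrak l,\mathfrak l]$ form a torsor under a pro-unipotent group, namely weight zero gauge transformations modulo the exponentials of the Cartan subalgebra. The finite group of automorphisms of $X$ preserving the form therefore fixes one of them. Choose such a twist $\mathcal F_\emptyset\in U\mathfrak m^{\otimes2}[[\hbar]]$. It is also a standard twist for $\mathfrak l$. Let $\psi_\emptyset$ be its normalized isomorphism.

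**Proposition.** *$\mathcal F_D=\mathcal F_\emptyset\mathcal F_D^{\rm rel}$ is a standard twist for $\mathfrak g_D$.*

*Proof.* The first condition follows from Proposition 4.4(1). The second follows from the fact that, for real $\lambda\neq0$, the imaginary part of $\int_a^\infty e^{-\mathrm i\lambda x}dx/x$ tends to $-\frac\pi2\operatorname{sgn}\lambda$, while its real part is even in $\lambda$. Finally, the oscillating components of $\Omega_{\mathfrak g_D}$ kill tensor products of highest weight vectors, so $\mathcal F_D^{\rm rel}$ fixes these. ∎

Let $\mathcal H_D$ be the Hopf algebra $U\mathfrak g_D[[\hbar]]$ with coproduct $\mathcal F_D\Delta\mathcal F_D^{-1}$. It contains $\mathcal H_\emptyset$ as a Hopf subalgebra.

## 5. Isomorphisms compatible with Levi subalgebras

### 5.1.

For a restricted root hyperplane $H$ of $\mathfrak g_D$, let $t_H$ be the sum of the $t_\beta$ over the positive restricted roots of $\mathfrak g_D$ vanishing on $H$. The form
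$$\omega_D=\sum t_H\,d\log\alpha_H$$
is flat. Indeed, the sum of the $t_H$ over the hyperplanes containing a given intersection is $C_{\mathfrak k'}-C_{\mathfrak m}$, for a subalgebra $\mathfrak k'$ whose enveloping algebra contains these $t_H$. For $i\in D$, let $P_i^D$ and $P_i^{D,0}$ be the elements attached in 4.3 to $\omega_D$ and the $i$th wall.

**Theorem.** *For every $D\subsetneq\mathbb D$, there is an algebra isomorphism $\varphi_D:\mathbf U_D\to U\mathfrak g_D[[\hbar]]$, equal to the identity modulo $\hbar$, with the following properties.*

1. *$\varphi_D(\mathbf U_D^\imath)=U\mathfrak k_D[[\hbar]]$, and $\varphi_D=\psi_\emptyset$ on $\mathbf U^\imath_\emptyset$.*
2. *$\varphi_i(\mathbf T_i)=n_iq^{t_i}$ on finite-dimensional modules.*
3. *For $i\in D$, we have $\varphi_D=\operatorname{Ad}(P_i^D)\circ\varphi_i$ on $\mathbf U_i^\imath$.*

The proof occupies 5.2–5.5. In 5.2–5.4 we take $D=i$, and drop the index $i$ from $\Theta,\Upsilon,\varpi,\bar\alpha,n,r,t$.

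### 5.2. The coideal in rank one

Identify $\mathbf U_i$ with $\mathcal H_i$ through the normalized isomorphism $\psi_i$. It extends $\psi_\emptyset$ by $(**)$. It commutes with the diagram automorphism $\tau$ of $\mathfrak g_i$, since $\tau$ fixes $\varpi$ and $\mathcal F_\emptyset$. Put
$$\mathcal B=\Theta\,U\mathfrak k_i[[\hbar]]\,\Theta^{-1}.$$
This algebra contains $\mathbf U_\emptyset^\imath=U\mathfrak m[[\hbar]]$. By Proposition 4.4(2), $\Delta\mathcal B\subset\mathcal B\otimes\mathbf U_i$.

**Lemma.** *After composing $\psi_i$ with $\operatorname{Ad}(e^{y})$ for some $y\in\hbar\mathbb C[[\hbar]]\varpi$, we have $\mathcal B=\mathbf U_i^\imath$.*

*Proof.* For $j\in i$, we construct by successive approximation a parameter $\varsigma_j'\equiv\varepsilon_j\bmod\hbar$ such that $B_j(\varsigma_j')\in\mathcal B$.

Suppose that $B_j(\varsigma'_j)=b+\hbar^mz$, with $b\in\mathcal B$ and $m\geq1$. Both $\operatorname{ad}\mathfrak h^\theta$ and the involution $\operatorname{Ad}\exp(\pi\mathrm i\varpi)$ preserve $\mathcal B$. We may therefore assume that $z$ has the same $\mathfrak h^\theta$-weight as $B_j$, and is odd for this involution.

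By (2.3), the reduction $z_0$ of $z$ satisfies
$$\Delta z_0-z_0\otimes1\in U\mathfrak k_i\otimes U\mathfrak g_i.$$
Under the PBW isomorphism, this says that all first partial derivatives of $z_0$ lie in $S\mathfrak k_i$. Thus $z_0\in U\mathfrak k_i+\mathfrak g_i$. Its parity and weight then give $z_0\in U\mathfrak k_i+\mathbb C\,\theta(f_j)$. Changing $\varsigma_j'$ at order $\hbar^m$ removes the second term, which completes the induction.

Since $\mathcal B\cap\hbar\mathbf U_i=\hbar\mathcal B$ and $\theta(f_j)\notin U\mathfrak k_i$, we also see that

$(\dagger)$ *any combination of the two terms of $B_j$ which lies in $\mathcal B$ is a multiple of $B_j(\varsigma'_j)$.*

For a suitable $c\in\mathbb C$, the automorphism $\operatorname{Ad}(e^{c\varpi})\tau$ commutes with $\theta$. It fixes $\varpi$, and hence preserves $\mathcal B$. By $(\dagger)$, the ratio $\varsigma'_j/\varsigma'_{\tau j}$ is independent of $\hbar$. Conjugating by some $e^y$ as in the statement therefore gives $\varsigma'=\varsigma$.

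Now $\mathbf U_i^\imath\subset\mathcal B$. The generators of $\mathbf U^\imath_i$ reduce to generators of $U\mathfrak k_i$, so the two algebras coincide. ∎

The modified $\psi_i$ still extends $\psi_\emptyset$ and commutes with $\tau$. Set $\varphi_i=\operatorname{Ad}(\Theta^{-1})\psi_i$. This proves (1) in rank one.

### 5.3. Two conjugation formulae

Let $S=\Theta nq^t\Theta^{-1}$. Statement (2) says that $S=T_r\Upsilon^{-1}$.

Conjugation by $n$ exchanges $\mathsf M_{\varpi}(t)$ and $\mathsf M_{-\varpi}(t)$. Lemma 4.5 therefore gives
$$Sq^{C_{\mathfrak m}}=\Theta\,nq^{C_{\mathfrak k_i}}\Theta^{-1}=NZ,\qquad N=nq^{t^0+C_{\mathfrak m}},$$
where $Z$ commutes with $\mathfrak m$, and $Z-1$ has positive weights. We shall compare $N$ with
$$N'=T_rq^{C_{\mathfrak m}}.$$

**Lemma.** *Let $j\in i$ and $k=\tau(j^*)$. There are units $c_j,c_j'\in\mathbb C[[\hbar]]$ such that*
$$N^{-1}B_jN=c_j\,ZB_kZ^{-1},\qquad N'^{-1}B_jN'=c_j'\,B_k^\sigma.\tag{5.1}$$

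*Proof.* The automorphism $\eta=\operatorname{Ad}(n^{-1})\theta$ of $\mathfrak g_i$ commutes with $\theta$ and fixes $\varpi$. It acts on $[\mathfrak l,\mathfrak l]$ as a diagram automorphism. It therefore fixes $\mathcal F_i$ and $\Theta$, and is a Hopf automorphism of $\mathcal H_i$ which preserves $\mathcal B$.

Moreover, $\eta$ maps $\alpha_j$ to $\alpha_k$. By $(**)$, it permutes the generators of $\mathbf U_i$ up to units, so $(\dagger)$ gives $\eta(B_j)=c_jB_k$. On $\mathcal B$, the map $\eta$ is conjugation by $(NZ)^{-1}$, since $C_{\mathfrak k_i}$ is central in $U\mathfrak k_i$. This proves the first formula.

By (2.2),
$$N'^{-1}=\bar T_{w_X}^2\,q^{-C_{\mathfrak h^\theta}}\,T_X^{-1}T_{w_i}^{-1}.$$
Using (2.1) and $w_X\alpha_{\tau k}=-\theta\alpha_k$, we find
$$T_X^{-1}T_{w_i}^{-1}(B_j)=-\varsigma_jK_k^{-1}\Big(F_k+\varsigma_j^{-1}K_kT_X^{-1}(E_{\tau k})\Big)K_k\;q^{-\alpha_k-\theta\alpha_k}.$$
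Conjugation by $q^{-C_{\mathfrak h^\theta}}$ removes the last factor, up to a scalar. Conjugation by $\bar T_{w_X}^2$ multiplies both terms by the same sign. Conjugation by $K_k^{-1}$ multiplies the ratio of the second term to the first by $q^{-2(\bar\alpha,\bar\alpha)}$. Finally,
$$\varsigma_j^{-1}q^{-2(\bar\alpha,\bar\alpha)}=\varsigma_{j^*}=\varsigma_{\tau k},$$
because $\varepsilon_j\varepsilon_{j^*}=1$. ∎

### 5.4. Proof of (2)

Let $V$ be a finite-dimensional simple $\mathfrak g_i$-module, and consider the operator
$$g=NN'^{-1}=nq^{t^0}T_r^{-1}$$
on $V[[\hbar]]$. It is congruent to $1$ modulo $\hbar$. It commutes with $\mathbf U_\emptyset$, because $\psi_\emptyset$ commutes with diagram automorphisms and $t^0$ commutes with $\mathfrak l$.

Compare the components of weight $-\bar\alpha$ in (5.1). They show that conjugation by $g$ rescales $T_X(E_{\tau j})K_j^{-1}$, and hence $E_{\tau j}$. The scaling factor is independent of $V$. It is the same for $j$ and $\tau j$, since $N$ and $N'$ are $\tau$-invariant. Therefore $g=ze^y$, where $z$ is a scalar and $y\in\hbar\mathbb C[[\hbar]]\varpi$ is independent of $V$.

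We have $2t^0=C_{\mathfrak g_i}-C_{\mathfrak l}$, so (2.2) gives $N'^2=N^2$. Since $ry=-y$, it follows that $z^2=1$, and so $z=1$. Formula (5.1) now reads
$$ZB_kZ^{-1}=F_k+\rho\,\varsigma_{\tau k}K_kT_X^{-1}(E_{\tau k}),\qquad\rho=e^{2\bar\alpha(y)}.$$
By (2.4), the same formula holds with $\Upsilon^{-1}$ in place of $Z$ and $1$ in place of $\rho$.

For $k,k'\in i$ and $x,x'\in\mathbf U^\imath_\emptyset$, compute $\operatorname{tr}(B_kxB_{k'}x')$ using each of these two conjugations. Only the cross terms have $\mathfrak a$-weight zero, so this trace is equal to $\rho$ times itself. On the adjoint representation, one of these traces is nonzero modulo $\hbar$. Indeed, the Killing form is nondegenerate on $\mathfrak k_{\bar\alpha}$, which is generated over $\mathfrak m$ by the classical limits of the $B_k$. Hence $\rho=1$ and $N=N'$.

It follows that $\Upsilon Z$ commutes with $\mathbf U_i^\imath$. It is the identity on the highest $\varpi$-weight space of $V$. By the Iwasawa decomposition, that space generates $V$ over $\mathfrak k_i$, and hence generates $V[[\hbar]]$ over $\mathbf U_i^\imath$. Thus $Z=\Upsilon^{-1}$, and $S=T_r\Upsilon^{-1}$. ∎

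### 5.5. Higher rank

Let $i\in D$, and write $P^0=P_i^{D,0}$. This element commutes with $\mathfrak l$.

Apply Proposition 4.3 with $y_H=\Delta(t_H^0)$ and $\mathfrak a$ acting on the second factor. The sum $y=\frac12\Delta(C_{\mathfrak g_D}-C_{\mathfrak l})$ differs from $\Omega_{\mathfrak g_D}$ by an element which does not affect $\mathsf M$, by 4.2. The same holds in rank one. We obtain
$$\mathcal F_D\,\Delta(P^0)=(P^0\otimes P^0)\,\mathcal F_i\,\mathsf M_{\bar\nu}(\Omega_{\mathfrak g_D}).$$
The last factor commutes with $\Delta(\mathfrak g_i)$. It is the twist of $\mathfrak g_D$ relative to $\mathfrak g_i$. Consequently, $\operatorname{Ad}(P^0):\mathcal H_i\to\mathcal H_D$ is a morphism of Hopf algebras.

Let $\psi_D:\mathbf U_D\to\mathcal H_D$ be as in Lemma 4.6. By $(**)$, the maps $\psi_D$ and $\operatorname{Ad}(P_i^{D,0})\psi_i$ agree on each generator of $\mathbf U_i$ up to a unit. The simple roots of $\mathfrak g_D$ are linearly independent. We may therefore rescale $\psi_D$ so that
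$$\psi_D=\operatorname{Ad}(P_i^{D,0})\,\psi_i\quad\text{on }\mathbf U_i,\qquad\text{for all }i\in D.$$

Now apply Proposition 4.3 with $y_H=t_H$. This gives
$$\Theta_DP_i^D=P_i^{D,0}\,\Theta_i\,\mathsf M_{\bar\nu}(C_{\mathfrak k_D}),$$
and the last factor commutes with $\mathfrak k_i$. Hence $\varphi_D=\operatorname{Ad}(\Theta_D^{-1})\psi_D$ satisfies (3).

Since $P_i^D\in U\mathfrak k_D[[\hbar]]$ and the $\mathfrak k_i$ generate $\mathfrak k_D$, statement (1) follows. This completes the proof of Theorem 5.1. ∎

## 6. The monodromy theorem

From now on, $\dim\mathfrak a\ge2$. Every $D\subset\mathbb D$ with $|D|\le2$ is then a proper subset.

### 6.1. Amalgams

The following is a version of the presentations of Berman [Be] and Kolb [Ko].

**Proposition.** *As an $\hbar$-adically complete algebra, $\mathbf U^\imath$ is the amalgam of the $\mathbf U_D^\imath$ with $|D|\le2$. Moreover, $\mathbf U^\imath/\hbar\mathbf U^\imath=U\widehat{\mathfrak k}$.*

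*Proof.* Let $\widetilde{\mathbf U}$ be this amalgam. By Theorem 5.1, its reduction modulo $\hbar$ is $U\widetilde{\mathfrak k}$, where $\widetilde{\mathfrak k}$ is the amalgam of the Lie algebras $\mathfrak k_D$. We first show that $\widetilde{\mathfrak k}\to\widehat{\mathfrak k}$ is bijective.

Grade $L\mathfrak g$ by giving $\mathfrak l$ degree $0$, and $f_j$ degree $-1$ for white $j$. The involution $\theta$ reverses this grading. Taking lowest components defines a filtration on $\widehat{\mathfrak k}$, with
$$\operatorname{gr}\widehat{\mathfrak k}=\mathfrak q:=\mathfrak m\oplus(L\mathfrak g)_{<0}.$$
By the Gabber–Kac theorem, $\mathfrak q$ is generated by $\mathfrak m$ and the $f_j$, subject to the Chevalley–Serre relations. Each of these relations involves at most two white nodes.

Filter $\widetilde{\mathfrak k}$ by giving $\mathfrak m$ degree $0$, and each $f_j+\theta f_j$ with $j$ white degree $1$. The maps $\mathfrak k_D\to\widetilde{\mathfrak k}$ are filtered, since $\operatorname{gr}\mathfrak k_D$ is generated by $\mathfrak m$ and the $f_j$. All the relations of $\mathfrak q$ therefore hold in $\operatorname{gr}\widetilde{\mathfrak k}$. We obtain a surjection $\mathfrak q\to\operatorname{gr}\widetilde{\mathfrak k}$ whose composition with $\operatorname{gr}\widetilde{\mathfrak k}\to\operatorname{gr}\widehat{\mathfrak k}$ is the identity. Hence $\widetilde{\mathfrak k}=\widehat{\mathfrak k}$.

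The map $\widetilde{\mathbf U}\to\mathbf U$ is thus injective modulo $\hbar$. Since $\mathbf U$ is torsion free, it is a closed embedding, and its image is $\mathbf U^\imath$. ∎

### 6.2. Transport from a face

Let $p$ lie in the open face labelled by $D$, and let $\nu$ be the point chosen in 4.4. Transport for $\nabla$ gives
$$Q_D=\lim_{\epsilon\to0}\operatorname{Hol}(p+\epsilon\nu\to\mu_0)\,\epsilon^{ht_D}\in\widehat Y{}^\imath.$$

**Lemma.** *For $i\in D$, we have $\operatorname{Ad}(P_i)=\operatorname{Ad}(Q_DP_i^D)$ on $U\mathfrak k_i[[\hbar]]$.*

*Proof.* In the coordinate $\nu'$ given by $\mu=p+\epsilon\nu'$, the form $\mathsf A$ is the sum of $h\omega_D$ and a regular form of size $O(\epsilon)$. Compute $P_i$ at the point $p+\epsilon\bar\nu$ of the $i$th wall, along a path through $p+\epsilon\nu$. In each degree, this gives
$$P_i\approx Q_D\,\epsilon^{-ht_D}P_i^D\,\epsilon^{ht_i}=Q_DP_i^D\,\epsilon^{-h(t_D-t_i)}.$$
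The element $t_D-t_i=C_{\mathfrak k_D}-C_{\mathfrak k_i}$ commutes with $\mathfrak k_i$. By 3.3, the restriction of $\operatorname{Ad}(P_i)$ to $U\mathfrak k_i[[\hbar]]$ is independent of $\epsilon$. The result follows by letting $\epsilon\to0$. ∎

### 6.3. The main theorem

Let $\mathfrak I$ be the kernel of the map $\mathbf U^\imath\to U\mathfrak k$ given by $\hbar=0$ and $t=1$.

**Theorem.** *Let $(\mathfrak g,\theta)$ be an irreducible symmetric pair of rank at least two. There is an injective homomorphism of $\mathbb C[[\hbar]]$-algebras*
$$\Psi:\mathbf U^\imath\longrightarrow\widehat Y{}^\imath$$
*with the following properties.*

1. *For every integrable $Y^\imath$-module $W$, the $\imath$quantum Weyl group operators $\mathbf T_i$, $i\in\mathbb D$, are defined on $\Psi^*W[[\hbar]]$. They coincide with the monodromy operators $S_i$ of $\nabla$.*
2. *Modulo $\hbar$, $\Psi$ maps $x(t)\in\widehat{\mathfrak k}$ to $\operatorname{Ad}(e^{u\mu_0})\,x(e^u)$.*
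3. *The image of $\Psi$ is dense.*
4. *If $\mathfrak k$ is semisimple, $\Psi$ induces an isomorphism $\varprojlim\mathbf U^\imath/\mathfrak I^n\cong\widehat Y{}^\imath$.*

*Proof.* For $|D|\le2$, define $\Psi=\operatorname{Ad}(Q_D)\varphi_D$ on $\mathbf U_D^\imath$. By Theorem 5.1(3) and Lemma 6.2, its restriction to $\mathbf U_i^\imath$ is $\operatorname{Ad}(P_i)\varphi_i$, which does not depend on $D$. Its restriction to $\mathbf U_\emptyset^\imath$ is $\psi_\emptyset$, since $\mathsf A$ commutes with $\mathfrak m$. By Proposition 6.1, these maps define a homomorphism on $\mathbf U^\imath$.

(1) As a $K$-module, $W$ is a direct summand of a finite-dimensional $G$-module $V$. Through $P_i$, the restriction of $\Psi^*W[[\hbar]]$ to $\mathbf U_i^\imath$ is therefore a summand of the $\mathbf U_i$-module $\varphi_i^*V[[\hbar]]$. By Theorem 5.1(2), $\mathbf T_i$ acts on it by $P_in_iq^{t_i}P_i^{-1}$. This is $S_i$, by (3.1).

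(2) Modulo $\hbar$, we have $\mathsf A=u\,d\mu$. Hence $P_i=e^{u(\mu_0-p)}$, with $p$ on the $i$th wall. If $x_\gamma t^m\in\mathfrak g_i$, then $\gamma(p)=-m$, so that
$$\operatorname{Ad}(e^{-up})x_\gamma=e^{mu}x_\gamma.$$
This proves (2) on each $\mathfrak k_i$, and these generate $\widehat{\mathfrak k}$.

The substitution $t=e^u$ embeds $U(L\mathfrak g)$ into the completion of $U(\mathfrak g[u])$. Since $\widehat Y$ is torsion free, $\Psi$ is injective.

(3) The leading terms of the elements of the image form a graded subalgebra of $Y^\imath$. By (2), it contains $\hbar$ and $U\mathfrak k$.

For $x\in\mathfrak p$, take a lift to $\mathbf U^\imath$ of $\frac12x(t-t^{-1})$. Its image has a leading term of degree one, congruent to $\widetilde J(x)$ modulo $\hbar Y$. The degree one part of $Y^\imath$ is
$$\hbar\,U\mathfrak k+U\mathfrak k\cdot\widetilde J(\mathfrak p).$$
By the PBW theorem for $\mathfrak g[u]$, it meets $\hbar Y$ in $\hbar\,U\mathfrak k$. The subalgebra of leading terms thus contains $\widetilde J(x)$, and is all of $Y^\imath$.

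(4) Let $\widehat{\mathfrak k}_a\subset\widehat{\mathfrak k}$ consist of the elements vanishing to order at least $a$ at $t=1$. Put $\xi=t+t^{-1}-2$ and $\zeta=t-t^{-1}$, so that $\zeta^2=\xi(\xi+4)$. Then
$$\widehat{\mathfrak k}_{2a}=\xi^a\mathfrak k[\xi]\oplus\xi^a\zeta\,\mathfrak p[\xi],\qquad\widehat{\mathfrak k}_{2a+1}=\xi^{a+1}\mathfrak k[\xi]\oplus\xi^a\zeta\,\mathfrak p[\xi].$$
Since $[\mathfrak k,\mathfrak k]=[\mathfrak p,\mathfrak p]=\mathfrak k$ and $[\mathfrak k,\mathfrak p]=\mathfrak p$, we have $[\widehat{\mathfrak k}_1,\widehat{\mathfrak k}_a]=\widehat{\mathfrak k}_{a+1}$ for $a\ge1$. By the PBW theorem, an element of $U\widehat{\mathfrak k}$ whose image under (2) has degree at least $n$ therefore lies in the image of $\mathfrak I^n$.

Clearly $\Psi(\mathfrak I^n)\subset\widehat Y_{\ge n}$. We show by induction on $n$ that $\Psi^{-1}(\widehat Y_{\ge n})=\mathfrak I^n$. Suppose that $\Psi(x)\in\widehat Y_{\ge n+1}$. By the previous paragraph, $x=x'+\hbar x''$ with $x'\in\mathfrak I^{n+1}$. Then $\Psi(x'')\in\widehat Y_{\ge n}$, so $x''\in\mathfrak I^n$ by induction. As $\hbar\in\mathfrak I$, we conclude that $x\in\mathfrak I^{n+1}$. Together with (3), this proves (4). ∎

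### 6.4. The diagonal pair

**Remark.** Let $\mathfrak g=\mathfrak g'\oplus\mathfrak g'$, with $\theta$ exchanging the two summands. Then $Y^\imath$ is a copy of the Yangian of $\mathfrak g'$, $\mathbf U^\imath$ is a copy of its quantum loop algebra, and $\nabla$ is the trigonometric Casimir connection of [TL2]. For $\mathfrak g'\ne\mathfrak{sl}_2$, Theorem 6.3 describes the monodromy of that connection by quantum Weyl group operators, with modules transported along $\Psi$. We have not compared $\Psi$ with the homomorphism of [GTL1].
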